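\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\bb}{\mathfrak b}
\newcommand{\negl}{\mathrm{negl.}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[A sharp threshold for selection by vanishing viscosity]{A sharp threshold for selection by vanishing viscosity\\ in the unforced 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

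\begin{document}

\begin{abstract}
We ask when the inviscid limit selects a solution of the 2D Euler equations, with no force and with a datum that does not depend on the viscosity. By a classical argument, an Euler solution with $\|\nabla u\|_{L^p}\le\Lambda(p)$ for all $p\ge2$ is selected if $\int^\infty dp/\Lambda(p)=\infty$. We prove that this condition is sharp. For every nondecreasing $\Lambda$ with a convergent integral, there is a compactly supported steady solution obeying the bound whose Navier--Stokes evolutions converge at no time $t\in(0,1]$ and have a continuum of subsequential limits. The datum is an arbitrarily small smooth perturbation of a radial vortex. For the radial vortex itself, perturbations smaller than every power of the viscosity can change the limit.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Outside the Yudovich class, the Euler equations on $\R^2$,
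\begin{equation}\label{E}
\p_tu+u\cdot\nabla u+\nabla P=0,\qquad \Div u=0,\qquad u|_{t=0}=u_0,
\end{equation}
can have several solutions. The Navier--Stokes equations
\begin{equation}\label{NS}
\p_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla P^\nu=\nu\Delta u^\nu,\qquad \Div u^\nu=0,\qquad u^\nu|_{t=0}=u_0,
\end{equation}
have exactly one Leray solution for each $\nu>0$. If $u^\nu$ converges as $\nu\to0^+$, one says that vanishing viscosity \emph{selects} its limit.

Albritton, Colombo and Mescolini \cite{ACM} studied selection in Vishik's forced example \cite{Vis}, with vorticity in $L^p$ for a fixed finite $p$. They found a power $\nu^{\kappa_{\rm c}}$ such that smaller perturbations of the datum leave the limit unchanged, while suitable perturbations of that size change it. Their non-uniqueness needs both a force and a $\nu$-dependent datum. The force has since been removed from the inviscid problem \cite{Cho,Coi,HQSZa,HQSZb}, and the manuscript \cite{Hex} announces, for each fixed finite $p$, a datum with $L^p$ vorticity and two vanishing viscosity limits.

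In this paper we find the exact point at which selection fails, on the scale of the $L^p$ norms of $\nabla u$. Let $\mathcal X=\bigcap_{2\le p<\infty}C([0,1];W^{1,p}(\R^2))$.

\begin{theorem}\label{thm:main}
Let $\Lambda:[2,\infty)\to[1,\infty)$ be nondecreasing.
\begin{enumerate}[leftmargin=*]
\item Suppose that $\int_2^\infty dp/\Lambda(p)=\infty$. If $u\in C([0,1];L^2)$ solves \eqref{E} and $\|\nabla u(t)\|_{L^p}\le\Lambda(p)$ for all $p\ge2$ and $t\in[0,1]$, then $u^\nu\to u$ in $\mathcal X$.
\item Suppose that $\int_2^\infty dp/\Lambda(p)<\infty$. There is a compactly supported steady solution $u_0$ of \eqref{E}, smooth away from the origin, with
\begin{equation}\label{envelope}
\|\nabla u_0\|_{L^p}\le\Lambda(p)\qquad\text{for all }p\ge2,
\end{equation}
for which the following holds. Along one sequence $\nu\to0^+$ we have $u^\nu\to u_0$ in $\mathcal X$. Along another, $u^\nu\to u^{\rm E}$ in $\mathcal X$, where $u^{\rm E}$ solves \eqref{E} and
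\[
u^{\rm E}(t)\ne u_0\qquad\text{for every }t\in(0,1].
\]
The subsequential limits of $u^\nu$ form a compact, connected and uncountable subset of $C([0,1];L^2)$.
\end{enumerate}
\end{theorem}

For example, solutions with $\|\nabla u\|_{L^p}\lesssim p\log p$ are always selected, and this is false for $p(\log p)^{1+\eps}$. Part (1) is the argument of Yudovich \cite{Yud}, as used for the inviscid limit in \cite{Che,Kel}. The new statement is part (2). Its proof also shows that there is in general no algebraic threshold like the one in \cite{ACM}.

\begin{theorem}\label{thm:radial}
In case (2) there is a compactly supported radial vortex $u_{\rm rad}$ satisfying \eqref{envelope}, which is selected by vanishing viscosity and has the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The datum in Theorem~\ref{thm:main}(2) can be chosen so that $u_0-u_{\rm rad}$ lies in $C_c^\infty(B_1)$ and is arbitrarily small in any given $C^l$.
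\item There are viscosities $\nu^{(k)}\to0^+$ and divergence-free $w^{(k)}\in C_c^\infty(B_1)$, with $\|w^{(k)}\|_{C^l}=O((\nu^{(k)})^q)$ for all $l$ and $q$, such that the Navier--Stokes solutions with data $u_{\rm rad}+w^{(k)}$ converge in $\mathcal X$ to an Euler solution that differs from $u_{\rm rad}$ at every $t\in(0,1]$.
\end{enumerate}
\end{theorem}

\subsection{The unstable vortex and the datum}
The datum is built from two profiles. The first is a smooth radial vortex $U$ supported in $\{2<|x|<4\}$. In a class of $m$-fold symmetric perturbations, $U$ has a simple dominant unstable eigenvalue $\lambda$ (Proposition~\ref{prop:vortex}). The second is a ring of $m$ small disjoint vortices,
\begin{equation}\label{seed}
w(x)=\sum_{l=1}^m\nabla^\perp\phi(x-x_l),\qquad x_l=e^{2\pi il/m},\qquad\phi\in C_c^\infty(B_{1/(2m)})\text{ radial}.
\end{equation}
For a small $\kappa\in(0,1/4]$ and an increasing sequence $\ell_j$ (Lemma~\ref{lem:scales}), put
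\[
R=\frac1{1-\kappa},\quad A_j=R^j,\quad r_j=e^{-\ell_j},\quad\rho_j=\frac{r_{j+1}}{r_j},\quad d_j=A_j^{-2},\quad\sigma_j=\rho_j^{1/2}.
\]
Given a large $J$ and a set $S\subset\{J,J+1,\dots\}$, define
\begin{equation}\label{datum}
u_0^S(x)=\sum_{j\ge J}A_jr_j\,U\Big(\frac x{r_j}\Big)+\sum_{j\in S}\sigma_jA_jd_jr_j\,w\Big(\frac x{d_jr_j}\Big).
\end{equation}
We call the terms of the first sum \emph{levels} and those of the second \emph{seeds}. All these vortices have disjoint supports, so $u_0^S$ is steady. Seed $n$ is designed to act at the viscosity
\[
\nu_n=\nu_0A_n(d_nr_n)^2,
\]
where $\nu_0\in(0,1]$ is fixed in Lemma~\ref{lem:seed}.

\subsection{Strategy of the proof}
If $S$ is finite and $\nu\to0^+$, the vortices interact only through Gaussian tails. These are too small for any instability to amplify, and $u^\nu\to u_0^S$. At $\nu=\nu_n$, on the other hand, the vortices of seed $n$ diffuse into each other and the solution leaves the steady state.

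\begin{theorem}[The cascade]\label{thm:cascade}
Suppose that $\int_2^\infty dp/\Lambda(p)<\infty$. The parameters can be chosen so that $\|\nabla u_0^S\|_{L^p}\lesssim\Lambda(p)$, uniformly in $p\ge2$ and $S$, and so that the following holds for some $T_0\in(0,1]$. For each $t\in(0,T_0]$ there are $c(t)>0$ and $n(t)$ such that, for every $S$ and every $n\in S$ with $n\ge n(t)$, the solution of \eqref{NS} with datum $u_0^S$ satisfies
\[
\|u^{\nu_n}(t)-u_0^S\|_{L^2}\ge c(t).
\]
\end{theorem}

A Baire category argument then produces a set $S$ with both behaviors. The proof of Theorem~\ref{thm:cascade} has three parts.

\subsubsection{The modified background}
Following \cite{ACM}, we compare the solution with the heat flow of the vortices. Each level is treated as a linear problem in a weighted $L^1$ space of vorticities, with the full velocity as drift. The linear estimate (Lemma~\ref{lem:linear}) needs no derivative of the perturbation or of the drift. It therefore tolerates viscosity, as well as the rough remains of the levels that have already broken up.

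\subsubsection{The initial layer}
Viscosity erases the levels $j>n$ and creates a multipole of order $m$ in seed $n$. Its far field excites the unstable mode of level $n$.

\subsubsection{The cascade}
An excited level $j+1$ excites level $j$ through a multipole of relative size $\rho_j^{m+2}$. Level $j$ then needs a time $O(\log(1/\rho_j)/A_j)$ to break up. These times are summable because $\int^\infty dp/\Lambda(p)<\infty$. We have only crude bounds on level $j+1$ after it breaks up. They suffice because the two growth rates are nearly resonant: the part of the signal emitted in the linear regime is enhanced by a factor $1/\kappa$ and dominates the rest.

\subsection{Further context}

\subsubsection{Non-uniqueness for the Euler equations}
Vishik's forced example \cite{Vis} is presented in \cite{Book} and simplified in \cite{CFMS}. The unforced examples of Choi \cite{Cho}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZa,HQSZb} are multiscale constructions in which an instability passes to ever larger scales. The closest to our result is \cite{HQSZb}. For arrays of radial vortices in disjoint discs, it shows that $\int^\infty dp/\Lambda(p)=\infty$ is the sharp condition on an envelope $\Lambda$ of the vorticity norms for uniqueness in \eqref{E}. That paper is inviscid, and its second solution is reached by perturbing the datum. It also transfers the instability through a multipole, with a ratio of time scales close to one, as we do.

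\subsubsection{Vanishing viscosity}
We know \cite{Hex} only through the accounts in \cite{Cho,HQSZa,HQSZb}. According to these, it uses concentric unstable profiles and proposes, for each finite $p>2$, two vanishing viscosity limits from one compactly supported datum. To our knowledge it is the first claim of non-selection for the unforced problem. Theorem~\ref{thm:main} treats all finite $p$ with one datum and reaches the optimal growth in $p$. Our proofs use no result from \cite{ACM,Cho,Coi,Hex,HQSZa,HQSZb}.

Several tools have older sources. Smoothing a piecewise constant unstable vortex is the approach of \cite{CFMS}. Keeping the perturbed velocity in the transport term and exploiting compactness is in the spirit of Lin \cite{Lin}. Splitting the vorticity into separately transported pieces is standard in vortex dynamics \cite{MP,Gal}. The creation of a far field by the Reynolds stress is the effect studied in \cite{BM}.

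\subsubsection{What remains open}
Our threshold is sharp for the velocity gradient. In terms of the vorticity alone, the Calder\'on--Zygmund inequality costs a factor $p$. Selection is known when $\int^\infty dp/(p\|\omega_0\|_{L^p})=\infty$ \cite{Yud,Kel}, while our examples allow any envelope $\Lambda$ of $\|\omega_0\|_{L^p}$ with $\int^\infty dp/\Lambda(p)<\infty$. We do not close this gap, which is also left open for uniqueness in \eqref{E}; see \cite{HQSZb}.

\section{Spectral problem}

We identify $\R^2$ with $\C$ and write $x=re^{i\theta}$, $\langle x\rangle=(1+|x|^2)^{1/2}$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $K[\omega]=\nabla^\perp\Delta^{-1}\omega$. The pairing $\langle f,g\rangle=\int fg\,dx$ is bilinear. For a vortex $U=\Omega(r)x^\perp$ with vorticity $W(r)$, the linearized operator and its transpose are
\[
\LL\omega=-U\cdot\nabla\omega-K[\omega]\cdot\nabla W,\qquad
\LL^\dagger\varphi=\Omega\,\p_\theta\varphi-\Delta^{-1}(r^{-1}W'\p_\theta\varphi).
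\]
Given $m\ge2$, let $\Pi(x)=\bar x^m$ and
\[
M(\zeta)=\langle\zeta,\Pi\rangle,\qquad I_k(\zeta)=\int|\zeta||x|^k\,dx,\qquad\|\zeta\|_X=\int|\zeta|\langle x\rangle^{2m}dx.
\]
Let $Y_k$ be the space of $C^2$ functions of the form $\varphi=q(r)e^{-ik\theta}$ for which the norm $\|\varphi\|_Y=\sum_{l\le2}\|\langle x\rangle^{-m}\nabla^l\varphi\|_\infty$ is finite.

\subsection{The unstable vortex}

\begin{proposition}\label{prop:vortex}
There are a smooth vortex $U$ supported in $\{2<|x|<4\}$, an integer $m\ge2$, a number $\lambda$ with $a:=\Re\lambda>0$, and smooth functions $\eta,\eta^\dagger$ with the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\eta=q(r)e^{im\theta}$ has compact support, $\LL\eta=\lambda\eta$, and $M(\eta)\ne0$.
\item $\eta^\dagger\in Y_m$, $\LL^\dagger\eta^\dagger=\lambda\eta^\dagger$, and $\langle\eta,\eta^\dagger\rangle=1$. In $B_2$ we have $\lambda\eta^\dagger=\beta\Pi$ with $\beta\ne0$. Outside $B_4$, $\eta^\dagger$ is a multiple of $r^{-m}e^{-im\theta}$.
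\item If $k\in m\Z$, $\varphi\in Y_k$ and $\langle\eta,\varphi\rangle=\langle\bar\eta,\varphi\rangle=0$, then $\|e^{t\LL^\dagger}\varphi\|_Y\le C_ke^{at/3}\|\varphi\|_Y$ for $t\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the Rayleigh equation.} Put $y=\log r$, and let $k\ge1$ and $\Im c>0$. We allow $dW=W_y\,dy$ to be a compactly supported measure. Let $f$ be the solution of
\begin{equation}\label{ray}
f_{yy}-k^2f=\frac{W_y}{\Omega-c}f
\end{equation}
that equals $e^{ky}$ near $-\infty$. Equivalently,
\begin{equation}\label{volterra}
f(y)=e^{ky}+\int_{-\infty}^y\frac{\sinh k(y-y')}k\,\frac{f\,dW}{\Omega-c}(y').
\end{equation}
Near $+\infty$ we have $f=D_k(c)e^{ky}+\tilde D_k(c)e^{-ky}$. The function $D_k$ is holomorphic, tends to $1$ as $|c|\to\infty$, and vanishes exactly when \eqref{ray} has a nontrivial decaying solution. At such a zero, $\tilde D_k\ne0$ and
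\begin{equation}\label{three}
f(y)=-\frac1{2k}\int e^{-k|y-y'|}\frac{f\,dW}{\Omega-c},\qquad
\int\frac{|f|^2\,dW}{|\Omega-c|^2}=0,\qquad
\int\frac{f^2\,dW}{(\Omega-c)^2}=2k\tilde D_kD_k'.
\end{equation}
For the second identity, test \eqref{ray} with $\bar f$ and take imaginary parts. For the third, integrate the derivative of the Wronskian of $f$ and $\p_cf$.

\textbf{Step 2: a piecewise constant vortex.} For small $h>0$, let $W$ vanish near the origin and jump by $(c_1,c_2,c_3)=(1,-1-e^{-2h},e^{-2h})$ at the radii $R_i=3e^{(i-2)h}$. Since $\sum c_i=\sum c_iR_i^2=0$, the velocity is supported in $\{R_1\le r\le R_3\}$. Moreover $\Omega(R_1)=\Omega(R_3)=0$ and $\Omega(R_2)=(1-e^{-2h})/2$. By \eqref{volterra}, $D_k(c)\prod_i(\Omega(R_i)-c)$ is a real cubic polynomial. So $D_k$ has at most one zero in $\{\Im c>0\}$, counted with multiplicity.

By the first identity in \eqref{three}, these zeros are the eigenvalues in $\{\Im c>0\}$ of the real matrix
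\[
\mathsf B_k=\operatorname{diag}(\Omega(R_i))+\frac1{2k}\big(c_ie^{-kh|i-l|}\big)_{i,l=1}^3.
\]
Take $h=3/(2k)$ and let $k\to\infty$. Then $2k\mathsf B_k$ converges. Its limit acts on vectors $(q,q',q)$ by the matrix $\left(\begin{smallmatrix}1+g^2&g\\-4g&1\end{smallmatrix}\right)$ with $g=e^{-3/2}$, whose discriminant $g^4-16g^2$ is negative. We fix a small $h$ for which some $D_k$ with $k\ge2$ has a zero.

\textbf{Step 3: smoothing.} Mollify $W$ in the variable $y$. This preserves the vanishing of the circulation, so the velocity stays supported in $\{2<r<4\}$. As the mollification scale tends to zero, $\Omega$ converges uniformly and $dW$ converges weakly with bounded mass. By \eqref{volterra}, each $D_k$ converges locally uniformly, and its zeros stay bounded.

Large $k$ are excluded uniformly in the mollification. Indeed, $\Omega\le\Omega(R_2)/4$ on the support of $(dW)_+$, and $\Omega\ge3\Omega(R_2)/4$ on that of $(dW)_-$. So $|\Omega-c|\ge\Omega(R_2)/4$ on one of the two supports. The second identity in \eqref{three} gives $\int|f|^2|\Omega-c|^{-2}|dW|\le C\|f\|_\infty^2$. The first identity and the Cauchy--Schwarz inequality then give $\|f\|_\infty\le Ck^{-1}\|f\|_\infty$, so $k\le C$.

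Let $m\ge2$ be the largest $k$ for which $D_k$ has a zero before mollification. By Hurwitz's theorem we can fix the mollification so that $D_m$ has a simple zero $c$, and every other zero $c'$ of any $D_k$ with $k\ge m$ satisfies $k\Im c'\le a/4$, where $a=m\Im c$.

\textbf{Step 4: conclusion.} For $k\ge1$, the operator $\LL^\dagger$ is bounded on $Y_k$. It is the sum of a compact operator and of multiplication by $-ik\Omega$, whose spectrum is imaginary. Its spectrum in $\{\Re z>0\}$ therefore consists of isolated eigenvalues of finite multiplicity. A function $\varphi$ is an eigenfunction with eigenvalue $-ikc'$ exactly when $(\Omega-c')\varphi=fe^{-ik\theta}$ for a decaying solution $f$ of \eqref{ray} with parameter $c'$. Set
\[
\lambda=-imc,\qquad\eta=\frac{W'f}{r(\Omega-c)}e^{im\theta},\qquad\eta^\dagger=\mathrm{const}\cdot\frac f{\Omega-c}e^{-im\theta}.
\]
Then $M(\eta)=-4\pi m\tilde D_m\ne0$, and the third identity in \eqref{three} allows the normalization $\langle\eta,\eta^\dagger\rangle=1$. This proves (i) and (ii). Since $\eta$ annihilates the range of $\LL^\dagger-\lambda$, the eigenvalue is algebraically simple. The rest of the spectrum on $Y_m,Y_{2m},\dots$ lies in $\{\Re z\le a/4\}$, which gives (iii) for $k>0$. Negative $k$ follow by conjugation, and $\LL^\dagger=0$ on $Y_0$.
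\end{proof}

\subsection{Multipoles}
Let $\mathcal A=\{1/2\le|x|\le5\}$ and $[\zeta]=\min(\|\zeta\|_1,I_m(\zeta))$.

\begin{lemma}\label{lem:multipole}
If $\zeta\in X$ is real, $m$-fold symmetric and has zero mean, then
\[
\|K[\zeta]\|_{L^1(\mathcal A)}\le C[\zeta],\qquad\big|\langle K[\zeta]\cdot\nabla W,\eta^\dagger\rangle+\beta M(\zeta)\big|\le CI_{2m}(\zeta).
\]
\end{lemma}

\begin{proof}
The bound by $\|\zeta\|_1$ is immediate. Averaging over rotations and using the zero mean,
\[
2\pi|K[\zeta](x)|=\Big|\int\frac{\zeta(z)}{x-z}\,dz\Big|=\frac1{|x|}\Big|\int\frac{\zeta(z)z^m}{x^m-z^m}\,dz\Big|,
\]
where $dz$ is Lebesgue measure. Since $\sup_z\int_{\mathcal A}|x^m-z^m|^{-1}dx<\infty$, this gives the bound by $I_m(\zeta)$. Next, $-\langle K[\zeta]\cdot\nabla W,\eta^\dagger\rangle=\langle\zeta,(\lambda+im\Omega)\eta^\dagger\rangle$. The function $(\lambda+im\Omega)\eta^\dagger$ is bounded and equals $\beta\Pi$ in $B_2$.
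\end{proof}

\subsection{A linear estimate with rough drift}
For $\mu\ge a/2$ and a nonnegative function $g$ of time, put
\begin{equation}\label{star}
g^*(t)=\sup_{0\le s\le t}e^{\mu(t-s)}g(s).
\end{equation}

\begin{lemma}\label{lem:linear}
Let $b$ be bounded and divergence free, and let $\omega\in C([0,T];X)$ be a real, $m$-fold symmetric solution of
\begin{equation}\label{lin}
\p_t\omega+b\cdot\nabla\omega-\nu\Delta\omega=\LL\omega+F,\qquad\omega(0)=0,
\end{equation}
with $\nu>0$ and $F\in L^\infty_tX$. Put $\alpha=\langle\omega,\eta^\dagger\rangle$ and $\bb(t)=\nu+\|\langle x\rangle^{-2}(|b|+|b\cdot x|)\|_\infty$. There are $C,\delta_0>0$, depending only on $U$, such that
\begin{align}
|\alpha'-\lambda\alpha-\langle F,\eta^\dagger\rangle|&\le C\bb\|\omega\|_X,\label{linA}\\
|M(\omega)-\alpha M(\eta)|&\le C(\bb\|\omega\|_X+\|F\|_X)^*,\label{linB}
\end{align}
and, as long as $\bb\le\delta_0$,
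\begin{equation}\label{linC}
\|\omega\|_X^*\le C(|\alpha|^*+\|F\|_X^*).
\end{equation}
\end{lemma}

\begin{proof}
Since $m+2\le2m$, we have $|\langle\omega,b\cdot\nabla\varphi+\nu\Delta\varphi\rangle|\le C\bb\|\omega\|_X\|\varphi\|_Y$. Testing \eqref{lin} with $\eta^\dagger$ gives \eqref{linA}. For $\varphi\in Y_k$ with $k\in m\Z$, let
$\varphi^\flat=\varphi-\langle\eta,\varphi\rangle\eta^\dagger-\langle\bar\eta,\varphi\rangle\overline{\eta^\dagger}$.
Test \eqref{lin} at time $s\le t$ with $e^{(t-s)\LL^\dagger}\varphi^\flat$. By Proposition~\ref{prop:vortex}(iii),
\begin{equation}\label{weak}
|\langle\omega(t),\varphi^\flat\rangle|\le C_\varphi\int_0^te^{a(t-s)/3}(\bb\|\omega\|_X+\|F\|_X)\,ds\le C_\varphi(\bb\|\omega\|_X+\|F\|_X)^*(t).
\end{equation}
The choice $\varphi=\Pi$ gives \eqref{linB}.

For \eqref{linC}, Kato's inequality and $U\cdot x=0$ yield
\[
\frac d{dt}\|\omega\|_X\le C\bb\|\omega\|_X+\|K[\omega]\cdot\nabla W\|_X+\|F\|_X.
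\]
The map $z\mapsto\frac{(\cdot-z)^\perp}{2\pi|\cdot-z|^2}\cdot\nabla W$ is continuous from $\R^2$ to $X$ and vanishes at infinity. So it is a uniform limit of finite sums $\sum_l\varphi_l(z)g_l$ with $g_l\in X$ and $\varphi_l\in C_c^\infty$. Truncating Fourier series in $\theta$, we may take each $\varphi_l$ in some $Y_k$. Only $k\in m\Z$ contribute, by the symmetry of $\omega$. Hence \eqref{weak} gives, for every $e>0$,
\[
\|K[\omega]\cdot\nabla W\|_X\le e\|\omega\|_X+C_e\big(|\alpha|+(\bb\|\omega\|_X+\|F\|_X)^*\big).
\]
Integrate in time, using $\int_0^tg\le2g^*(t)/a$. Then choose $e$ small and $\delta_0$ small in terms of $e$.
\end{proof}

\section{The modified background}

Until the end of Section~\ref{sec:nonlinear} we assume that $\int_2^\infty dp/\Lambda(p)<\infty$. The parameters are chosen in this order: $U$; then $\phi$ and $\nu_0$; then the constants $\delta_1,L,\delta,\kappa,\tau_{\rm s}$ of Section~\ref{sec:nonlinear}; then the sequence $\ell_j$; and last $J$. Constants $C,c$ depend only on $U,\phi,\nu_0$. Constants $C_*,c_*$ may depend on everything chosen before $J$. The symbol $o(1)$ denotes a quantity that tends to zero as $J\to\infty$, uniformly in $S$, in the indices $i,j,n\ge J$, and in time.

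\subsection{The scales}

\begin{lemma}\label{lem:scales}
There is a sequence $\ell_j\ge2$, $j\ge0$, such that
\[
\Lambda(\ell_j)\ge A_j,\qquad\ell_{j+1}\ge R^{1/2}\ell_j,\qquad\sum_j\frac{\ell_{j+1}}{A_j}<\infty,\qquad\limsup_{j\to\infty}\frac{\ell_{j+1}}{\ell_j}=\infty.
\]
For this sequence, $\|\nabla u_0^S\|_p\le C_*\Lambda(p)$ for all $p\ge2$ and all $S$.
\end{lemma}

\begin{proof}
Let $p_j=1+\inf\{p\ge2:\Lambda(p)\ge R^j\}$. Then
\[
\sum_jp_jR^{-j}\le C_*+\int_2^\infty\sum_{R^j>\Lambda(p)}R^{-j}\,dp<\infty.
\]
The sequence $\ell_j=\sum_{i\le j}R^{(j-i)/2}p_i$ has the first three properties. For the fourth, choose successively $j_1<j_2<\cdots$ with $\ell_{j_k-1}\le k^{-3}R^{j_k}$, adding $k^{-2}R^{j_k}$ to $p_{j_k}$ at each step. This keeps $\sum p_jR^{-j}$ finite and gives $\ell_{j_k}\ge k\ell_{j_k-1}$.

Next, $\|\nabla u_0^S\|_p\le C\sum_jA_je^{-2\ell_j/p}$. If $i$ is the first index with $\ell_i>p$, then $A_i\le R\Lambda(p)$. The terms with $j<i$ sum to at most $C_*A_i$. The others are at most $A_iR^{j-i}\exp(-2R^{(j-i)/2})$.
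\end{proof}

In particular, for $j\ge J$,
\begin{equation}\label{gaps}
\rho_j\le\exp(-c_*A_j^{1/2}),\qquad\ell_{j+1}\le A_j.
\end{equation}
So $\rho_j$ and $\sigma_j$ are $o(1)$ times any fixed power of $d_j$.

\subsection{Decomposition of the solution}
Fix $S$ and $n\in S$. Let $u$ solve \eqref{NS} with datum $u_0^S$ and $\nu=\nu_n$, for $0\le t\le1$. The velocity is bounded and $m$-fold symmetric. We call seed $n$ \emph{active} and the other seeds \emph{dormant}. In the \emph{units of level $j$}, lengths are measured in $r_j$, vorticities in $A_j$, and time is $\tau=A_jt\in[0,A_j]$. We keep the same letters for rescaled quantities. The viscosity is $\nu_0d_n^2$ in the units of level $n$, and at most $\rho_j^2$ in those of a level $j<n$.

For $i\le n$ we define the modified background $\tilde u_i$ as follows. Apply $e^{\nu t\Delta}$ to level $i$, and to each vortex of seed $i$ if that seed is present and dormant. Multiply each result by a fixed cutoff, suitably rescaled, which is radial about the center of that vortex and equals one near its initial support. For $U$ the cutoff is supported in $\{1<|x|<5\}$, and for the vortices of $w$ it is supported in $B_{1/m}(x_l)$. Let $\tilde u_i$ be the sum, $\tilde\omega_i=\curl\tilde u_i$, and $\tilde u=\sum_{i\le n}\tilde u_i$. At each time $\tilde u$ is a sum of disjointly supported radial vortices, so $\tilde u\cdot\nabla\tilde\omega_i=0$. Let $H$ be the heat flow of the vorticity of the active seed, without cutoff.

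We call a quantity \emph{negligible} if it is at most $\exp(-c_*A_n^3)$. By \eqref{gaps}, this property survives changes of units and multiplication by $e^{C_*A_n}$. We have $\nu t\le A_n^{-3}r_n^2$. All the vortices in $\tilde u$ have size at least $cr_n$ and lie in $\{|x|\ge r_n\}$. Gaussian bounds therefore show that
\[
(\p_t-\nu\Delta)\tilde\omega_i,\qquad K[H]\cdot\nabla\tilde\omega_i,\qquad\tilde u\cdot\nabla H,\qquad H\tilde u
\]
are negligible in $X$.

Let $\Theta_i$ solve $(\p_t+u\cdot\nabla-\nu\Delta)\Theta_i=0$, starting from the vorticity of level $i$ together with that of its dormant seed, if any. Let $\Theta_{\rm s}$ solve the same equation starting from the active seed. Define, for $J\le i\le n$,
\[
\omega_i=\Theta_i-\tilde\omega_i,\qquad\zeta_{n+1}=\Theta_{\rm s}-H+\sum_{l>n}\Theta_l,\qquad\zeta_i=\zeta_{i+1}+\omega_i,
\]
and put $v=u-\tilde u=K[H]+K[\zeta_J]$. The functions $\omega_i$ and $\zeta_i$ are $m$-fold symmetric, have zero mean, and are continuous in time with values in $X$. By $L^1$ contraction, the maximum principle and the disjointness of the initial supports,
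\begin{equation}\label{crude}
\|\Theta_i\|_1+\|\tilde\omega_i\|_1\le CA_ir_i^2,\qquad\|\Theta_i\|_\infty+\|\tilde\omega_i\|_\infty+\Big\|\sum_{l<i}\omega_l\Big\|_\infty\le CA_i
\end{equation}
in the original units. The bounds on $\Theta_i$ also hold for $i>n$.

In the units of a level $i\le n$, and for $\zeta$ as in Lemma~\ref{lem:multipole}, we have
\begin{equation}\label{back}
|\tilde u-U|\le o(1)\langle x\rangle^2,\qquad|\tilde u\cdot x|\le\frac{|x|^2}{A_i},\qquad\|K[\zeta]\cdot\nabla(\tilde\omega_i-W)\|_X\le o(1)[\zeta].
\end{equation}
For the first bound, the heat flow changes $U$ by $O(A_n^{-3})$ in $C^2$. The smaller vortices have velocity $o(1)$. The larger ones have velocity $O(|x|)$ and lie in $\{|x|\ge d_{i-1}/(2\rho_{i-1})\}$. For the second bound, only dormant seeds have a radial velocity, and in the original units it is at most $C\sigma_lA_l|x|\le|x|$. The third follows from Lemma~\ref{lem:multipole}, applied at scale $1$ for the level and at scale $d_i$ for its seed; the seed contributes $C\sigma_id_i^{-m}[\zeta]$.

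Now $(\p_t+u\cdot\nabla-\nu\Delta)\omega_i=-K[\zeta_J]\cdot\nabla\tilde\omega_i+\negl$ So, in its own units, $\omega_i$ solves \eqref{lin} with $b=u-U$ and
\begin{equation}\label{leveli}
\begin{gathered}
\bb\le o(1)+C\|v\|_\infty,\qquad F=-K[\zeta_{i+1}]\cdot\nabla W+F',\\
\|F'\|_X\le o(1)\big(I_m(\zeta_{i+1})+\|\omega_i\|_X\big)+C\sum_{l<i}\|\omega_l\|_1+\negl
\end{gathered}
\end{equation}

\begin{lemma}[Moments]\label{lem:moments}
In the units of a level $j\le n$, let $(\p_\tau+u\cdot\nabla-\nu\Delta)g=G$ on $[\tau',\tau]$, and let $D\ge\int_{\tau'}^\tau\|v\|_\infty+\sqrt{\nu(\tau-\tau')}$. Then, for $0\le k\le2m$,
\[
I_k(g(\tau))\le C\int|g(\tau')|(|x|+D)^kdx+C\int_{\tau'}^\tau\!\!\int|G|(|x|+D)^kdx\,ds.
\]
\end{lemma}

\begin{proof}
By \eqref{back}, the weight $\varphi=(|x|^2+D^2)^{k/2}$ satisfies
\[
|u\cdot\nabla\varphi|+\nu|\Delta\varphi|\le C\big(\|v\|_\infty D^{-1}+A_j^{-1}+\nu D^{-2}\big)\varphi.
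\]
The bracket has time integral at most $3$. Apply Gr\"onwall's lemma to $\int|g|\varphi$.
\end{proof}

\subsection{The outer levels}
Fix $j\in[J,n]$ and work in the units of level $j$. In \eqref{star} take
\[
\mu=a(1-\kappa/2),\qquad\text{so that}\qquad a/R<\mu<a.
\]
Let $E$ be a continuous function on $[0,A_j]$ with $E\ge e^{-C_*A_n}$, to be specified later. Negligible quantities are then $o(1)E$. Our bootstrap quantity is
\begin{equation}\label{N}
N=\Big(\|\omega_j\|_X+I_m(\zeta_{j+1})+\sum_{i<j}\|\omega_i\|_1+E\Big)^*.
\end{equation}
Since $e^{-\mu\tau}N$ is nondecreasing, we have $N^*=N$ and $\int_0^\tau N^{1/2}\le CN(\tau)^{1/2}$.

\begin{lemma}\label{lem:outer}
As long as $N\le1$,
\begin{equation}\label{outer}
\|v\|_\infty\le CN^{1/2}+\begin{cases}C\rho_j,&j<n,\\C\sigma_nd_n,&j=n,\end{cases}
\qquad\qquad\sum_{i<j}\|\omega_i\|_1\le o(1)N.
\end{equation}
\end{lemma}

\begin{proof}
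Apply $\|K[g]\|_\infty\le C\|g\|_1^{1/2}\|g\|_\infty^{1/2}$ and \eqref{crude} to $\omega_j$, to $\sum_{i<j}\omega_i$, and to each of the smaller pieces. This gives the first bound.

Let $i<j$. In the units of level $i$ we have $\|v\|_\infty=o(1)$, hence $\bb=o(1)$. In those units the rate in \eqref{star} is $\mu A_j/A_i\ge\mu R>a$. So \eqref{linA} gives $|\alpha|^*\le C_*(\bb\|\omega_i\|_X+\|F\|_X)^*$. With \eqref{linC}, \eqref{leveli} and Lemma~\ref{lem:multipole}, we obtain
\[
\|\omega_i\|_X^*\le C_*\Big(I_m(\zeta_{i+1})+\sum_{l<i}\|\omega_l\|_1\Big)^*+\negl
\]
Return to the units of level $j$, and put $\hat r_i=r_i/r_j$ and $y_i=\int|\omega_i|\langle x/\hat r_i\rangle^{2m}dx$. Since $\zeta_{i+1}=\zeta_j+\sum_{i<l<j}\omega_l$ and $I_m(\zeta_j)\le N$, the last inequality becomes
\[
y_i^*\le C_*\Big(\hat r_i^{-m}N+\sum_{i<l<j}(r_l/r_i)^my_l^*+\sum_{l<i}y_l^*\Big)+\negl
\]
Thus $Z=\max_{i<j}\hat r_iy_i^*$ satisfies $Z\le C_*N+o(1)Z$. Therefore $\sum_{i<j}y_i\le2\rho_{j-1}Z=o(1)N$.
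\end{proof}

\section{Initial layer}

We first choose the seed. Put
\[
H_0(\tau)=e^{\nu_0\tau\Delta}\curl w,\qquad M_0(\tau)=\int_0^\tau\langle H_0,K[H_0]\cdot\nabla\Pi\rangle\,ds.
\]

\begin{lemma}\label{lem:seed}
One can choose $\phi$ in \eqref{seed} and $\nu_0\in(0,1]$ so that $\int_0^\infty e^{-\lambda\tau}M_0(\tau)\,d\tau\ne0$.
\end{lemma}

\begin{proof}
Let $\psi=e^{t\Delta}\sum_l\phi(\cdot-x_l)$ and $Q(t)=\langle\Delta\psi,\nabla^\perp\psi\cdot\nabla\Pi\rangle$. Integration by parts gives
\[
\overline{Q(t)}=-4im(m-1)\int(\p_{\bar x}\psi)^2x^{m-2}\,dx.
\]
Suppose first that $\phi$ is a Dirac mass, and let $G_t$ be the heat kernel. We have $\p_{\bar x}G_t=-xG_t/(4t)$ and $G_t(x-y)G_t(x-z)=G_{2t}(y-z)G_{t/2}(x-\frac{y+z}2)$. By the mean value property, the last integral equals
\[
-\frac1{64t^2}\sum_{l,l'}G_{2t}(x_l-x_{l'})(x_l-x_{l'})^2\Big(\frac{x_l+x_{l'}}2\Big)^{m-2}.
\]
The diagonal terms vanish. As $t\to0^+$ the neighboring pairs dominate, and their terms are equal and nonzero. So $Q(t_0)\ne0$ for some $t_0>0$. This persists when $\phi$ is a sufficiently concentrated radial mollifier, which we now fix.

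The function $Q$ grows at most polynomially. Its Laplace transform $\hat Q$ is holomorphic in $\{\Re z>0\}$ and not identically zero. The integral in the statement equals $(\lambda\nu_0)^{-1}\hat Q(\lambda/\nu_0)$, which is nonzero for some $\nu_0\in(0,1]$.
\end{proof}

\begin{proposition}[The initial layer]\label{prop:layer}
Let $j=n$, $\eps_0=\sigma_n^2d_n^{m+2}$ and $E=\eps_0(1+\tau)^{2m}$. As long as $N\le1$,
\begin{equation}\label{inner}
I_m(\zeta_{j+1})\le CE+o(1)N,\qquad I_{2m}(\zeta_{j+1})\le(o(1)+CN^{1/2})N.
\end{equation}
If $N\le C_*\eps_0$ on a fixed interval $[0,\tau_{\rm s}]$, then $M(\zeta_{n+1})=\eps_0(M_0+o(1))$ on that interval.
\end{proposition}

\begin{proof}
Write $d=d_n$ and $\sigma=\sigma_n$, so that $\rho_n=\sigma^2$ and $H=\sigma H_0(x/d,\tau)$. The difference $\xi=\Theta_{\rm s}-H$ vanishes initially and solves
\[
(\p_\tau+u\cdot\nabla-\nu\Delta)\xi=-v\cdot\nabla H+\negl
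\]
By \eqref{outer}, $\int_0^\tau\|v\|_\infty\le C(\sigma d\tau+N^{1/2})$. So Lemma~\ref{lem:moments} applies on $[0,\tau]$ with a multiple of $D=d(1+\tau)+N^{1/2}$. For $s\le\tau$ we have $\int|\nabla H(s)|(|x|+D)^kdx\le C\sigma dD^k$. The function $\sum_{l>n}\Theta_l$ starts in $B_d$ with mass at most $C\sigma^4$. Hence, for $0\le k\le2m$,
\begin{equation}\label{xi}
I_k(\xi)\le C\sigma d\big(\sigma d(1+\tau)+N^{1/2}\big)D^k,\qquad I_k\Big(\sum_{l>n}\Theta_l\Big)\le C\sigma^4D^k.
\end{equation}
Note that $\sigma\le d$, $d(1+\tau)=o(1)$, and $D^m\le C(d^m(1+\tau)^m+N)$. For $k=m$, the only term in \eqref{xi} that is not evidently bounded by $CE+o(1)N$ is
\[
\sigma d^{m+1}(1+\tau)^mN^{1/2}=d^{m/2}E^{1/2}N^{1/2}=o(1)N.
\]
For $k=2m$ there is an extra factor $D^m\le o(1)+CN^{1/2}$. This proves \eqref{inner}.

Now suppose that $N\le C_*\eps_0$ on $[0,\tau_{\rm s}]$. Then $N^{1/2}\le C_*\sigma d^2$, and \eqref{xi} gives $I_k(\xi)\le C_*\sigma^2d^{k+2}$. Since $\|\xi\|_\infty\le C\sigma$, it follows that
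\[
\|v-K[H]\|_\infty\le C_*(\sigma^{3/2}d+\sigma^2+\sigma d^2)=o(1)\sigma d.
\]
The polynomial $\Pi$ is harmonic. So $M(H)=0$ and $\frac d{d\tau}M(\xi)=\langle H+\xi,u\cdot\nabla\Pi\rangle$. We have
\[
\langle H,K[H]\cdot\nabla\Pi\rangle=\eps_0M_0',\qquad\langle H,(u-K[H])\cdot\nabla\Pi\rangle=o(1)\eps_0.
\]
Moreover $|\tilde u|\le C|x|^2$, because $|\tilde u|\le C|x|$ and $\tilde u=0$ in $B_1$. Thus
\[
|\langle\xi,u\cdot\nabla\Pi\rangle|\le C\|v\|_\infty I_{m-1}(\xi)+CI_{m+1}(\xi)=o(1)\eps_0.
\]
Finally, $|M(\sum_{l>n}\Theta_l)|\le C_*\sigma^4d^m=o(1)\eps_0$.
\end{proof}

\section{Nonlinear argument: Proof of Theorem~\ref{thm:cascade}}\label{sec:nonlinear}

Put $t_{n+1}=0$ and
\[
T_j=\frac{2(m+2)}a\sum_{i\ge j}\frac{\ell_{i+1}}{A_i}.
\]
By Lemma~\ref{lem:scales}, $T_j\to0$, and we may assume that $T_J\le1/2$.

\begin{proposition}\label{prop:induction}
For suitable $\delta,\kappa$ and $J$, and for $j=n,n-1,\dots,J$, there are times $t_j\in(t_{j+1},T_j]$ and numbers $\gamma_j$ with $|\gamma_j|=\delta|M(\eta)|$ such that the following holds in the units of level $j$. We have $\tau_j:=A_jt_j\ge1/(a\kappa)$, and for $0\le\tau\le\tau_j$,
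\begin{align}
I_m(\zeta_j)+I_{2m}(\zeta_j)&\le e^{\mu(\tau-\tau_j)},\label{H1}\\
|M(\zeta_j)-\gamma_je^{\lambda(\tau-\tau_j)}|&\le\delta^{5/4}e^{\mu(\tau-\tau_j)}.\label{H2}
\end{align}
If $j<n$, then also
\begin{equation}\label{H3}
|\langle\curl u,\eta^\dagger\rangle|\ge\rho_j^{m+2}\qquad\text{for }A_jt_{j+1}\le\tau\le\tau_j.
\end{equation}
\end{proposition}

\begin{proof}
We argue by downward induction on $j$, in the units of level $j$. The constant $L\ge4$ below is large and $\delta$ is small; both depend only on $U,\phi,\nu_0$.

\textbf{Step 1: the incoming signal.} We define a size $\eps=o(1)$, an arrival time $\tau_{\rm in}$, and the function $E$ in \eqref{N}.

If $j=n$, use Lemma~\ref{lem:seed} to fix $\tau_{\rm s}$ so large that
\begin{equation}\label{taus}
|\beta|\Big|\int_0^{\tau_{\rm s}}e^{\lambda(\tau_{\rm s}-\tau)}M_0\,d\tau\Big|\ge2L(1+\tau_{\rm s})^{2m}.
\end{equation}
Take $\tau_{\rm in}=\tau_{\rm s}$, $\eps=\eps_0(1+\tau_{\rm s})^{2m}$, and $E$ as in Proposition~\ref{prop:layer}.

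If $j<n$, take $\tau_{\rm in}=A_jt_{j+1}$ and $\eps=\rho_j^{m+2}$. Let $E=\eps e^{\mu R(\tau-\tau_{\rm in})}$ for $\tau\le\tau_{\rm in}$, and $E=\eps(1+\tau-\tau_{\rm in})^{2m}$ afterwards.

In both cases $E\ge e^{-C_*A_n}$, and
\begin{equation}\label{Ebound}
E\le C_*\eps e^{\mu R(\tau-\tau_{\rm in})}\quad(\tau\le\tau_{\rm in}),\qquad E\le\eps(1+\tau-\tau_{\rm in})^{2m}\quad(\tau\ge\tau_{\rm in}).
\end{equation}

We claim that \eqref{inner} also holds for $j<n$, as long as $N\le1$. Write $\rho=\rho_j$. Passing from the units of level $j+1$ to those of level $j$ multiplies $I_k$ by $R\rho^{k+2}$. So the claim follows from \eqref{H1} at level $j+1$ when $\tau\le\tau_{\rm in}$.

For later times consider $\Theta=\Theta_{\rm s}+\sum_{i>j}\Theta_i$, which solves the homogeneous advection--diffusion equation and has mass at most $C\rho^2$. The difference $\Theta-\zeta_{j+1}=H+\sum_{j<i\le n}\tilde\omega_i$ satisfies $I_k\le C\rho^{k+2}$ at all times. Hence $I_k(\Theta(\tau_{\rm in}))\le C\rho^{k+2}$ for $k=m,2m$. Lemma~\ref{lem:moments} on $[\tau_{\rm in},\tau]$, together with \eqref{outer} and $\nu\le\rho^2$, gives
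\[
I_k(\zeta_{j+1})\le C\rho^2\big(\rho(1+\tau-\tau_{\rm in})+N^{1/2}\big)^k,\qquad k=m,2m.
\]
This implies \eqref{inner}, since $m\ge2$ and $E\le N$.

\textbf{Step 2: reduction to one amplitude.} Let $\alpha=\langle\omega_j,\eta^\dagger\rangle$. By \eqref{leveli}, \eqref{outer} and \eqref{inner}, the function $\omega_j$ solves \eqref{lin} with
\begin{equation}\label{bF}
\bb\le o(1)+CN^{1/2},\qquad\|F'\|_X\le o(1)N,\qquad\|F\|_X\le CE+o(1)N.
\end{equation}
Fix $\delta_1\le1$ so that $N\le\delta_1$ implies $\bb\le\delta_0$. As long as $N\le\delta_1$, Lemmas~\ref{lem:multipole} and~\ref{lem:linear} give
\begin{align}
N&\le C(|\alpha|^*+E^*),\label{Nbound}\\
|\alpha'-\lambda\alpha-\beta M(\zeta_{j+1})|&\le(o(1)+CN^{1/2})N.\label{ode}
\end{align}
Since $|M|\le I_m$, we also have
\begin{equation}\label{ode2}
|\alpha'-\lambda\alpha|\le CE+(o(1)+CN^{1/2})N.
\end{equation}

\textbf{Step 3: the amplitude at time $\tau_{\rm in}$.} Put $\hat E=\eps e^{\mu R(\tau-\tau_{\rm in})}$. Initially $N\le C_*\eps$. Suppose that $N\le\eps^{1/2}$ on $[0,\tau']\subset[0,\tau_{\rm in}]$, and let $Z=\sup_{[0,\tau']}N/\hat E$. Since $\mu R>a$, estimates \eqref{Ebound} and \eqref{ode2} give $|\alpha|\le C_*(1+o(1)Z)\hat E$. Then \eqref{Nbound} gives $Z\le C_*+o(1)Z$. By continuity, $N\le C_*\hat E$ on all of $[0,\tau_{\rm in}]$. Integrating \eqref{ode},
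\[
\alpha(\tau_{\rm in})=\beta\int_0^{\tau_{\rm in}}e^{\lambda(\tau_{\rm in}-\tau)}M(\zeta_{j+1})\,d\tau+o(1)\eps.
\]
We claim that
\begin{equation}\label{start}
L\eps\le|\alpha(\tau_{\rm in})|\le C_*\eps.
\end{equation}
The upper bound is already proved. For $j=n$, the lower bound follows from Proposition~\ref{prop:layer} and \eqref{taus}. For $j<n$, \eqref{H2} at level $j+1$ reads
\[
\big|M(\zeta_{j+1})-R\eps\gamma_{j+1}e^{\lambda R(\tau-\tau_{\rm in})}\big|\le R\delta^{5/4}\hat E.
\]
Since $1-1/R=\kappa$ and $\mu-a/R=a\kappa/2$, the integral above differs from
\[
\frac{\eps\gamma_{j+1}}{\lambda\kappa}\big(1-e^{-\lambda\kappa\tau_{j+1}}\big)
\]
by at most $2\eps\delta^{5/4}/(a\kappa)$. Also $|e^{-\lambda\kappa\tau_{j+1}}|\le1/2$. Hence
\[
|\alpha(\tau_{\rm in})|\ge\frac{|\beta|\eps}\kappa\Big(\frac{\delta|M(\eta)|}{2|\lambda|}-\frac{2\delta^{5/4}}a\Big)-o(1)\eps.
\]
The bracket is positive for small $\delta$. Once $L$ and $\delta$ are fixed, we choose $\kappa$ so small that \eqref{start} holds.

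\textbf{Step 4: growth.} Let $\mu'=(a+\mu)/2$. Let $\tau_j\in[\tau_{\rm in},A_j]$ be maximal such that
\begin{equation}\label{boot}
N(\tau)\le\delta_1,\qquad|\alpha(\tau)|\le\delta,\qquad|\alpha(\tau)|\ge\tfrac12e^{\mu'(\tau-s)}|\alpha(s)|
\end{equation}
whenever $\tau_{\rm in}\le s\le\tau\le\tau_j$. On this interval, \eqref{start} gives
\begin{equation}\label{low}
\tfrac L2\,\eps e^{\mu'(\tau-\tau_{\rm in})}\le|\alpha|\le1.
\end{equation}
So $\tilde E:=\eps e^{\mu(\tau-\tau_{\rm in})}$ satisfies both $\tilde E\le|\alpha|$ and $\tilde E\le\eps^{1-\mu/\mu'}=o(1)$. Step 3, \eqref{Ebound} and \eqref{boot} give $E^*\le C_*\tilde E$ and $|\alpha|^*\le2|\alpha|+C_*\tilde E$. By \eqref{Nbound}, $N\le C|\alpha|+C_*\tilde E$. Therefore
\begin{equation}\label{cone}
N\le C|\alpha|+o(1),\qquad N\le C_*|\alpha|,\qquad N^{3/2}\le C|\alpha|^{3/2}+o(1)|\alpha|.
\end{equation}
Inserting this in \eqref{ode2},
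\[
\Big|\frac{\alpha'}\alpha-\lambda\Big|\le\frac CL(1+\tau-\tau_{\rm in})^{2m}e^{-\mu'(\tau-\tau_{\rm in})}+C|\alpha|^{1/2}+o(1).
\]
By \eqref{boot}, the first two terms on the right have time integral at most $C/L+C\delta^{1/2}$. We choose $L$ and $\delta$ so that this is at most $1/2$. Then
\begin{equation}\label{rate}
\Big|\log\frac{|\alpha(\tau)|}{|\alpha(s)|}-a(\tau-s)\Big|\le\frac12+o(1)(\tau-s).
\end{equation}
This improves the third inequality in \eqref{boot}, as $e^{-1/2}>1/2$ and $\mu'<a$. For small $\delta$, \eqref{cone} improves the first.

By \eqref{low}, $\tau_j\le\tau_{\rm in}+\frac2a\log(1/\eps)$. The right side is at most $A_jT_j$, by the definition of $\eps$ and $\tau_{\rm in}$, and by \eqref{gaps} when $j=n$. In particular $\tau_j<A_j$. So the interval can end only because $|\alpha(\tau_j)|=\delta$. Finally, \eqref{start} and \eqref{rate} give $\tau_j-\tau_{\rm in}\ge c\log(1/\eps)-C_*\ge1/(a\kappa)$.

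\textbf{Step 5: the outgoing signal.} Put $G(\tau)=e^{\mu(\tau-\tau_j)}$. We have $N(\tau_j)\le C\delta$ and $E^*(\tau_j)=o(1)$. By the definition \eqref{star}, on all of $[0,\tau_j]$,
\[
N\le C\delta G,\qquad E\le o(1)G.
\]
Here $C$ is independent of $\delta$ and $\kappa$. Since $I_m(\zeta_j)+I_{2m}(\zeta_j)\le CN$, this proves \eqref{H1} for small $\delta$.

Next, \eqref{ode2} gives $|\alpha'-\lambda\alpha|\le o(1)G+C\delta^{3/2}G^{3/2}$. Integrate backward from $\tau_j$, using $\mu<a$ and $3\mu/2\ge5a/4$. We get
\[
|\alpha(\tau)-\alpha(\tau_j)e^{\lambda(\tau-\tau_j)}|\le(C\delta^{3/2}+o(1))G.
\]
By \eqref{linB} and \eqref{bF}, the same bound holds for $|M(\omega_j)-\alpha M(\eta)|$. By \eqref{inner}, $|M(\zeta_{j+1})|\le o(1)G$. This proves \eqref{H2} with $\gamma_j=\alpha(\tau_j)M(\eta)$, for small $\delta$.

It remains to prove \eqref{H3} for $j<n$. We have $\langle\tilde\omega_i,\eta^\dagger\rangle=0$ for every $i$. Indeed, the levels are radial, while each vortex of a seed has a radial vorticity of zero mean in a disc where $\eta^\dagger$ is harmonic. Also $|\eta^\dagger|\le C\min(1,|x|^m)$ and $I_m(H)=o(1)\eps$. So on $[\tau_{\rm in},\tau_j]$, by \eqref{outer}, \eqref{inner}, \eqref{low} and \eqref{cone},
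\[
|\langle\curl u,\eta^\dagger\rangle-\alpha|\le CE+o(1)N\le(C/L+o(1))|\alpha|\le|\alpha|/2
\]
for large $L$. Since $|\alpha|\ge2\eps$, \eqref{H3} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cascade}]
The bound on $\nabla u_0^S$ is in Lemma~\ref{lem:scales}. Let $T_0=1/(a\kappa A_J)$, so that $T_0\le t_J\le1/2$. Given $t\in(0,T_0]$, choose $n(t)$ with $T_{n(t)}<t$. If $n\ge n(t)$, then $t\in[t_{j+1},t_j]$ for some $j\in[J,n(t))$. In the units of level $j$ we have $\langle\curl u_0^S,\eta^\dagger\rangle=0$, as in Step 5, and $\nabla\eta^\dagger\in L^2$. Integrating by parts in \eqref{H3} and returning to the original units,
\[
\|u(t)-u_0^S\|_2\ge c\min_{J\le j<n(t)}A_jr_j^2\rho_j^{m+2}.\qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:radial}}

We use the following standard compactness statement; compare \cite{CCS}.

\begin{lemma}\label{lem:compact}
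Consider solutions of \eqref{NS} with viscosities tending to zero, whose data converge to $u_0$ in $W^{1,p}$ for all $p\in[2,\infty)$. A subsequence converges in $\mathcal X$ to a solution of \eqref{E}.
\end{lemma}

\begin{proof}
The energy and the $L^p$ norms of the vorticity do not increase. So the solutions are bounded in $L^\infty_tW^{1,p}$, and their time derivatives are bounded in $L^\infty_tH^{-1}$. A subsequence converges locally uniformly, and weakly in $W^{1,p}$ uniformly in time, to a solution $u$ of \eqref{E}. This solution is regular enough to be used as a test function, so it conserves energy. By \cite{DL}, it also conserves $\|\curl u\|_p$. Hence no norm is lost in the weak limit, along any convergent sequence of times. Uniform convexity gives strong convergence, uniformly in time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The difference $u^\nu-u$ is bounded in $L^\infty$, uniformly in $\nu$. So $y=\nu+\|u^\nu-u\|_2^2$ satisfies
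\[
y'\le\nu\|\nabla u\|_2^2+2\int|\nabla u||u^\nu-u|^2\le C\nu+C\Lambda(p)y^{1-1/p}\qquad(p\ge2).
\]
While $q=\log(1/y)\ge2$, the choice $p=q$ gives $q'\ge-C\Lambda(q)$. Hence $\int_{q(t)}^{\log(1/\nu)}dp/\Lambda(p)\le C$. The divergence of the integral forces $q\to\infty$ as $\nu\to0^+$, uniformly on $[0,1]$. Lemma~\ref{lem:compact} upgrades the convergence to $\mathcal X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and Theorem~\ref{thm:radial}]
Write $u^\nu_S$ for the solution of \eqref{NS} with datum $u_0^S$, and put $u_{\rm rad}=u_0^\emptyset$.

\textbf{Step 1: finitely many seeds.} If $S$ is finite, then $u_0^S$ is a finite sum of radial vortices, one of which is $u_{\rm rad}$, with supports at positive mutual distances. Let $\hat u=e^{\nu t\Delta}u_0^S$. The self-interaction of each vortex in $\hat u\cdot\nabla\hat u$ is a gradient. The cross terms are $O(e^{-c/\nu})$ in $L^2$ for $t\le1$; in this step the constants depend on $S$. Also $\|\nabla\hat u\|_\infty\le C(\nu t)^{-1/2}$, since $u_0^S$ is bounded. The energy estimate gives
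\[
\sup_{t\le1}\|u_S^\nu-\hat u\|_2\le C\exp(-c\nu^{-1}+C\nu^{-1/2}).
\]
So $u_S^\nu\to u_0^S$ in $C([0,1];L^2)$. In particular, $u_{\rm rad}$ is selected.

\textbf{Step 2: the seeds are smooth.} By Lemma~\ref{lem:scales} there is an infinite set $S_0\subset\{J,J+1,\dots\}$ along which $\ell_{n+1}/\ell_n\to\infty$. Let $w_n$ denote seed $n$. We have
\[
\|w_n\|_{C^l}\le C_l\,e^{-(\ell_{n+1}-\ell_n)/2}A_n(d_nr_n)^{1-l},
\]
while $\log A_n$, $\log(1/(d_nr_n))$ and $\log(1/\nu_n)$ are $O(\ell_n)$. So $\|w_n\|_{C^l}=O(\nu_n^q)$ along $S_0$, for all $l$ and $q$. Consequently $u_0^S-u_{\rm rad}\in C_c^\infty(B_1)$ for all $S\subset S_0$. After finitely many elements are removed from $S_0$, this difference is as small as we wish in a given $C^l$.

\textbf{Step 3: the choice of $S$.} Give the family of subsets of $S_0$ the product topology. The map $S\mapsto u_0^S$ is continuous into $L^2$. At fixed $\nu>0$, the solution of \eqref{NS} depends continuously on its datum in $L^2$. Hence the sets
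\[
O_k=\Big\{S\subset S_0:\ \sup_{t\le1}\|u^\nu_S(t)-u_0^S\|_2<1/k\text{ for some }\nu<1/k\Big\}
\]
are open. By Step 1 they contain every finite $S$, so they are dense. There are only countably many finite sets. By Baire's theorem, some infinite $S$ lies in every $O_k$.

For this $S$ we have $u_S^\nu\to u_0^S$ along a sequence $\nu\to0^+$, and the convergence holds in $\mathcal X$ by Lemma~\ref{lem:compact}. By the same lemma, a subsequence of $(u_S^{\nu_n})_{n\in S}$ converges in $\mathcal X$ to an Euler solution $u^{\rm E}$. By Theorem~\ref{thm:cascade}, $u^{\rm E}(t)\ne u_0^S$ for all $t\in(0,T_0]$. Applying Theorem~\ref{thm:cascade} instead to the sets $\{n\}$, $n\in S_0$, gives the sequence in Theorem~\ref{thm:radial}(b), with $(0,T_0]$ in place of $(0,1]$.

\textbf{Step 4: normalization.} For $c_0>0$, the field $c_0u^\nu(x,c_0t)$ solves \eqref{NS} with viscosity $c_0\nu$ and datum $c_0u_0$. Take $c_0\le T_0$ so small that $c_0\|\nabla u_0^S\|_p\le\Lambda(p)$ for all $p$ and $S$. This gives \eqref{envelope} and extends the conclusions of Step 3 to $(0,1]$.

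Finally, $\nu\mapsto u^\nu$ is continuous from $(0,\infty)$ to $C([0,1];L^2)$. By Lemma~\ref{lem:compact}, the closures of the sets $\{u^\nu:\nu\le1/k\}$ are compact. They are also connected and nested. Their intersection, which is the set of subsequential limits, is therefore compact and connected. It contains two distinct points, so it is uncountable.
\end{proof}

\begin{thebibliography}{HQSZ26b}

\bibitem[ABC+24]{Book} D. Albritton, E. Bru\'e, M. Colombo, C. De Lellis, V. Giri, M. Janisch and H. Kwon, \emph{Instability and non-uniqueness for the 2D Euler equations, after M. Vishik}, Annals of Mathematics Studies 219, Princeton University Press, 2024.

\bibitem[ACM25]{ACM} D. Albritton, M. Colombo and G. Mescolini, \emph{Vanishing viscosity non-unique solutions to the forced 2D Euler equations}, arXiv:2507.19257.

\bibitem[BM02]{BM} L. Brandolese and Y. Meyer, \emph{On the instantaneous spreading for the Navier--Stokes system in the whole space}, ESAIM Control Optim. Calc. Var. 8 (2002), 273--285.

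\bibitem[CFMS24]{CFMS} \'A. Castro, D. Faraco, F. Mengual and M. Solera, \emph{A proof of Vishik's nonuniqueness theorem for the forced 2D Euler equation}, arXiv:2404.15995.

\bibitem[Che96]{Che} J.-Y. Chemin, \emph{A remark on the inviscid limit for two-dimensional incompressible fluids}, Comm. Partial Differential Equations 21 (1996), 1771--1779.

\bibitem[Cho26]{Cho} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem[CCS21]{CCS} G. Ciampa, G. Crippa and S. Spirito, \emph{Strong convergence of the vorticity for the 2D Euler equations in the inviscid limit}, Arch. Ration. Mech. Anal. 240 (2021), 295--326.

\bibitem[Coi26]{Coi} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$}, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

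\bibitem[DL89]{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem[Gal11]{Gal} T. Gallay, \emph{Interaction of vortices in weakly viscous planar flows}, Arch. Ration. Mech. Anal. 200 (2011), 445--490.

\bibitem[Hex26]{Hex} The Hexagon manuscript, preprint (2026), prepared by U. Pappalettera and M. Sorella; cited here as described in \cite{Cho,HQSZa,HQSZb}.

\bibitem[HQSZ26a]{HQSZa} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem[HQSZ26b]{HQSZb} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations}, arXiv:2610.40552.

\bibitem[Kel04]{Kel} J. P. Kelliher, \emph{The inviscid limit for two-dimensional incompressible fluids with unbounded vorticity}, Math. Res. Lett. 11 (2004), 519--528.

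\bibitem[Lin04]{Lin} Z. Lin, \emph{Nonlinear instability of ideal plane flows}, Int. Math. Res. Not. 2004, no. 41, 2147--2178.

\bibitem[MP93]{MP} C. Marchioro and M. Pulvirenti, \emph{Vortices and localization in Euler flows}, Comm. Math. Phys. 154 (1993), 49--61.

\bibitem[Vis18]{Vis} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid}, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem[Yud95]{Yud} V. I. Yudovich, \emph{Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid}, Math. Res. Lett. 2 (1995), 27--38.

\end{thebibliography}

\end{document}
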